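\documentclass[11pt,a4paper]{amsart}

\usepackage{amscd,amssymb,amsmath,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{maintheorem}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eh}{\mathrm{\acute{e}h}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title[Koll\'ar's theorems for proper rigid analytic morphisms]
{Koll\'ar's theorems for proper rigid analytic morphisms via the Hodge theory of a fibre}
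\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification\/}: 14F17, 14G22, 14F30, 14B05}

\keywords{Rigid analytic space, canonical sheaf, injectivity theorem, vanishing theorem, Du Bois singularity}

\begin{abstract}
We prove Koll\'ar's injectivity, torsion-freeness and vanishing theorems for every proper morphism from a smooth rigid analytic space over a $p$-adic field. No projectivity or algebraicity is assumed, and log canonical boundaries are allowed. In this generality the corresponding statements for complex manifolds are false. We also show that Koll\'ar's decomposition theorem fails for a smooth family of Tate curves over an abelian surface.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $f:Y \to X$ be a proper morphism with $Y$ smooth, and let $\omega_Y$ be the canonical sheaf. The sheaves $R^if_*\omega_Y$ carry much of what is known about the positivity of fibrations. In algebraic geometry they are governed by the following theorem of \cite{Ko1} and \cite{Ko2}.

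\begin{theorem}[J. Koll\'ar]
\label{Kollar}
Let $f:Y \to X$ be a surjective morphism of complex projective varieties with $Y$ smooth. Then:
\begin{enumerate}
\item
$R^if_*\omega_Y$ is torsion-free for every $i$.

\item
$H^j(X,R^if_*\omega_Y \otimes L)=0$ for every $j>0$ and every ample line bundle $L$.

\item
$Rf_*\omega_Y \cong \bigoplus_i R^if_*\omega_Y[-i]$.
\end{enumerate}
\end{theorem}

The first two assertions come from an \textit{injectivity theorem}, which was extended to pairs by Esnault and Viehweg \cite{EV}, Ambro \cite{Am} and Fujino \cite{Fu}. In complex analytic geometry, Takegoshi \cite{Ta} proved such theorems under a K\"ahler hypothesis, and some hypothesis of this kind is necessary. The geometric genus jumps in a smooth family of threefolds found by Nakamura \cite{Na}, which produces torsion in $R^1f_*\omega_Y$. There are also families of complex tori over curves with negative Hodge bundle (see \cite[\S~15]{Ue}). In rigid analytic geometry, Murayama \cite{Mu1}, \cite{Mu2} obtained these theorems for \textit{projective} morphisms, by proving them for schemes of characteristic zero and applying GAGA. A general proper morphism of rigid spaces has no relatively ample line bundle and need not be algebraizable, and it is not covered by that method.

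This article determines what remains of Theorem \ref{Kollar} for all proper morphisms over $p$-adic fields. Fix a complete non-archimedean extension $K$ of $\QQ_p$. Our principal result is the following (see Theorem \ref{injectivity}, Corollary \ref{torsionfree} and Theorem \ref{vanishing}).

\begin{maintheorem}
\label{main}
Let $f:Y \to X$ be a proper morphism of rigid spaces over $K$ with $Y$ smooth. Let $\Theta$ be a $\QQ$-divisor on $Y$ with simple normal crossing support and coefficients in $[0,1]$. Let $M$ be a line bundle on $Y$ such that $M \sim_{\QQ} \Theta$ locally over $X$.
\begin{enumerate}
\item
If $D$ is an effective divisor supported on the fractional part of $\Theta$, then
$$
R^if_*(\omega_Y \otimes M) \to R^if_*(\omega_Y \otimes M(D))
$$
is injective for every $i$.

\item
If $Z \subset X$ is a closed analytic subset and $f^{-1}(Z)$ contains no stratum of $(Y,\Theta)$, then $R^if_*(\omega_Y \otimes M)$ has no nonzero local section supported in $Z$. In particular, $R^if_*\omega_Y$ is torsion-free when $Y$ is connected, $X$ is reduced and $f$ is surjective.

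\item
Let $g:X \to S$ be proper and let $L$ be a $g$-ample line bundle. If $M \sim_{\QQ} \Theta+\epsilon f^*L$ locally over $S$ for some rational $\epsilon>0$, then
$$
R^jg_*R^if_*(\omega_Y \otimes M)=0 \quad \mbox{for all } j>0 \mbox{ and all } i.
$$
\end{enumerate}
\end{maintheorem}

The last assertion of Theorem \ref{Kollar} does not survive (see Theorem \ref{Heisenberg}).

\begin{maintheorem}
There is a smooth proper morphism $f:Y \to A$ from a rigid threefold onto an abelian surface over $K$ such that $Rf_*\omega_Y$ is not the direct sum of its shifted cohomology sheaves.
\end{maintheorem}

The terminology is fixed in \S~\ref{notation}. As an application, we show that $f_*\omega_{Y/X}^{k}$ is nef for every fibration of a smooth proper rigid space over a curve $X$. This gives Iitaka's inequality when $X$ has genus at least two (see Corollary \ref{nef}). Both statements fail for compact complex manifolds.

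The difference from complex geometry goes back to Scholze's theorem \cite{Sch}, proved with perfectoid spaces, that the Hodge--de Rham spectral sequence of a smooth proper rigid space degenerates without a K\"ahler hypothesis. Guo \cite{G1}, \cite{G2} extended it to singular proper spaces. When $Y$ itself is proper, degeneration leads to injectivity in the classical way. For a general base, the usual algebraic proof first compactifies the family, and this step is not available over an affinoid space. We instead apply Hodge theory to divisors inside a single fibre of $f$, which is always proper. Let $\fm$ be the ideal of the corresponding point of $X$. Roots of a general element of a high power of $\fm$ allow us to move a class in the kernel from one infinitesimal neighbourhood of the fibre to the next. The ingredients are as follows.

\begin{enumerate}
\item[$\bullet$]
Guo's theorems on infinitesimal and \'eh cohomology (see Theorem \ref{Guo}).

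\item[$\bullet$]
The principle that degeneration lifts coherent cohomology classes to nilpotent thickenings. For schemes this is due to Du Bois and Jarraud \cite{DJ}; see also \cite{KK}. We need it for pairs (see Lemma \ref{lifting}).

\item[$\bullet$]
The cyclic covers of Esnault and Viehweg \cite{EV}, together with van der Put's Serre duality (see Proposition \ref{key}).

\item[$\bullet$]
Temkin's principalization theorem and the generic smoothness theorem of Bhatt and Hansen (see \S~\ref{blowups}).
\end{enumerate}

\section{Notation and conventions}
\label{notation}

We write $C$ for the completed algebraic closure of $K$. A \textit{point} of a rigid space means a classical point. We use Kiehl's theorems \cite{Ki} for a proper morphism $f:Y \to X$ and a coherent sheaf $\cF$. The sheaves $R^if_*\cF$ are coherent, and for a point $x$ with ideal $\fm$ we have
\begin{equation}
\label{formal}
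(R^if_*\cF)_x^{\wedge} \cong \varprojlim_k H^i(Y,\cF/\fm^k\cF).
\end{equation}
Higher direct images commute with flat base change and with extension of the ground field. The latter is faithfully flat, so Main Theorem \ref{main} may be proved over $C$. \textit{Except in Theorem \ref{Heisenberg}, all spaces below are over $C$.}

A \textit{simple normal crossing} (snc) divisor on a smooth space is a locally finite union of smooth divisors meeting transversally. For a $\QQ$-divisor $\Theta$, we write $\lfloor \Theta \rfloor$, $\lceil \Theta \rceil$ and $\{\Theta\}$ for its round-down, round-up and fractional part. A \textit{pair} $(Y,\Theta)$ consists of a smooth space $Y$ and a $\QQ$-divisor $\Theta$ with snc support and coefficients in $[0,1]$. Its \textit{strata} are the connected components of $Y$ and of the intersections of components of $\lfloor \Theta \rfloor$. The notation $M \sim_{\QQ} \Theta$ means that $M^r \cong \cO_Y(r\Theta)$ for some $r>0$ with $r\Theta$ integral. If $L$ is a line bundle and $G$ is an effective divisor, possibly non-reduced, then $L|_G:=L/L(-G)$. For relative ampleness, GAGA and Serre vanishing over an affinoid base, see \cite{Co}.

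\section{Du Bois spaces and their thickenings}

The \textit{\'eh topology} on rigid spaces is generated by \'etale covers, universal homeomorphisms, and the covers $\mathrm{Bl}_ZW \sqcup Z \to W$ attached to blow-ups. Let $\Omega^{\bullet}_{\eh}$ be the sheafified de Rham complex and put $\cO_{\eh}:=\Omega^0_{\eh}$. Let $\underline{\Omega}^0_W$ be the derived direct image of $\cO_{\eh}$ on $W$. We quote the following from \cite{G1} and \cite{G2}.

\begin{theorem}[H. Guo]
\label{Guo}
Let $W$ be a quasi-compact separated rigid space over $C$.
\begin{enumerate}
\item
The cohomology sheaves of $\underline{\Omega}^0_W$ are coherent, and $\underline{\Omega}^0_W \cong \cO_W$ if $W$ is smooth. The functor $R\Gamma((-)_{\eh},\cO_{\eh})$ is insensitive to nilpotents and satisfies descent for blow-up squares.

\item
The infinitesimal cohomology $R\Gamma_{\mathrm{inf}}(W/C)$ is a filtered complex whose zeroth graded piece is $R\Gamma(W,\cO_W)$. There is a natural filtered map
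$$
R\Gamma_{\mathrm{inf}}(W/C) \to R\Gamma(W_{\eh},\Omega^{\bullet}_{\eh}),
$$
which is an isomorphism of the underlying complexes.

\item
If $W$ is proper, the spectral sequence $H^j(W_{\eh},\Omega^i_{\eh}) \Rightarrow H^{i+j}(W_{\eh},\Omega^{\bullet}_{\eh})$ degenerates at $E_1$.
\end{enumerate}
\end{theorem}

Suppose that $W=Z_1 \cup Z_2$ is a closed cover. The blow-up of $W$ along $Z_1 \cap Z_2$ is the disjoint union of the blow-ups of $Z_1$ and $Z_2$. Hence (1) also gives a Mayer--Vietoris triangle for closed covers.

\begin{definition}
A rigid space $W$ is \textit{Du Bois} if $\cO_W \to \underline{\Omega}^0_W$ is a quasi-isomorphism.
\end{definition}

\begin{lemma}
\label{toric}
Suppose that every point of $W$ has a neighbourhood isomorphic to an open subspace of $V^{\mathrm{an}}$, where $V$ is a reduced union of orbit closures in a normal toric variety. Then $W$ is Du Bois.
\end{lemma}

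\begin{proof}
By coherence, the property can be checked near each point. A hyperresolution of $V$ built from blow-up squares computes the algebraic Du Bois complex \cite{DB}. By Theorem \ref{Guo} (1), its analytification computes $\underline{\Omega}^0_{V^{\mathrm{an}}}$. By GAGA it is therefore enough to know that $V$ is Du Bois. Each orbit closure is a normal toric variety, so it has rational singularities and is Du Bois. Scheme-theoretic intersections of reduced unions of orbit closures are again reduced unions of orbit closures. The assertion follows from the Mayer--Vietoris triangle, by induction on the number of orbits in $V$.
\end{proof}

\begin{lemma}
\label{lifting}
Let $Z'$ be a proper rigid space and let $\Sigma' \subset Z'$ be a closed subspace. Assume that $Z:=Z'_{\mathrm{red}}$ and $\Sigma:=\Sigma'_{\mathrm{red}}$ are Du Bois. Then
$$
H^j(Z',\cI_{\Sigma' \subset Z'}) \to H^j(Z,\cI_{\Sigma \subset Z})
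$$
is surjective for every $j$.
\end{lemma}

\begin{proof}
Let $W$ be any proper rigid space. By Theorem \ref{Guo} (2) and (3), the composite
$$
H^j_{\mathrm{inf}}(W/C) \to H^j(W,\cO_W) \to H^j(W_{\eh},\cO_{\eh})
$$
is surjective. Hence so is the second map.

Take for $W$ two copies of $Z'$ glued along $\Sigma'$. This is the finite $Z'$-space with structure sheaf $\cO_{Z'} \times_{\cO_{\Sigma'}} \cO_{Z'}$. It has an involution exchanging the two copies, and the anti-invariant part of its structure sheaf is $\cI_{\Sigma' \subset Z'}$. By Mayer--Vietoris, the anti-invariant part of $R\Gamma(W_{\eh},\cO_{\eh})$ is the fibre of
$$
R\Gamma(Z_{\eh},\cO_{\eh}) \to R\Gamma(\Sigma_{\eh},\cO_{\eh}).
$$
Since $Z$ and $\Sigma$ are Du Bois, this fibre is $R\Gamma(Z,\cI_{\Sigma \subset Z})$. Taking anti-invariants in the above surjection gives the lemma.
\end{proof}

\section{Blow-ups and general hypersurfaces}
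\label{blowups}

We recall two results, from \cite{Te2} and \cite[Theorem 1.1]{BH} respectively.

\begin{theorem}
\label{tools}
Let $Y$ be a quasi-compact smooth rigid space.
\begin{enumerate}
\item
{\rm (M. Temkin)} Fix an snc divisor on $Y$, called the boundary, and a coherent ideal $\cI$ with nowhere dense zero locus. There is a finite sequence of blow-ups after which $\cI$ defines a divisor whose union with the total transform of the boundary is snc. Each centre is smooth, lies over $V(\cI)$, and has simple normal crossings with the boundary and the earlier exceptional divisors.

\item
{\rm (B. Bhatt, D. Hansen)} A quasi-compact morphism from $Y$ to a reduced rigid space is smooth over a dense open subset of the target.
\end{enumerate}
\end{theorem}

\begin{lemma}
\label{Bertini}
Let $Y$ be quasi-compact and smooth, let $B$ be an snc divisor, and let $s_0,\ldots,s_r$ generate a line bundle on $Y$. Then some $C$-linear combination of the $s_i$ has as zero scheme a smooth divisor $H$, possibly empty, which has no component in common with $B$ and for which $B+H$ is snc.
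\end{lemma}

\begin{proof}
We may assume that $r \ge 1$. Let $T$ be one of the finitely many strata of $(Y,B)$. The incidence space $\{\sum a_is_i=0\} \subset T \times \mathbb{P}^r$ is a $\mathbb{P}^{r-1}$-bundle over $T$, hence is smooth. By Theorem \ref{tools} (2), its fibres over a dense open subset of $\mathbb{P}^r$ are empty or smooth of dimension $\dim T-1$. Choose a point lying in all of these open subsets.
\end{proof}

\begin{lemma}
\label{modification}
Let $(Y,\Theta)$ be a quasi-compact pair and let $M \sim_{\QQ} \Theta$. Let $\cI$ be a coherent ideal such that $V(\cI)$ contains no stratum. Then there are a sequence of blow-ups $\pi:Y' \to Y$ with centres over $V(\cI)$, a pair $(Y',\Theta')$ and a line bundle $M' \sim_{\QQ} \Theta'$ with the following properties.
\begin{enumerate}
\item
$\cI\cO_{Y'}=\cO_{Y'}(-E)$ for a divisor $E$ which contains no stratum of $(Y',\Theta')$, and $E+\Theta'$ has snc support.

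\item
$\Theta'$ is the strict transform of $\Theta$ plus an exceptional divisor.

\item
$R\pi_*(\omega_{Y'} \otimes M') \cong \omega_Y \otimes M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{tools} (1) with boundary $\Supp \Theta$. It is enough to define $\Theta'$ and $M'$ for one blow-up with connected centre of codimension $c \ge 2$. Let $F$ be the exceptional divisor and write $\pi^*\Theta=\widetilde{\Theta}+\mu F$, with $\widetilde{\Theta}$ the strict transform. At most $c$ components of $\Theta$ contain the centre, and the centre is not a stratum. Thus $0 \le \mu<c$. Put
$$
\Theta':=\widetilde{\Theta}+\{\mu\}F, \qquad M':=\pi^*M(-\lfloor \mu \rfloor F).
$$
Then $M' \sim_{\QQ} \Theta'$. The strata of $(Y',\Theta')$ are the strict transforms of those of $(Y,\Theta)$, so none of them lies over $V(\cI)$. Finally,
$$
\omega_{Y'} \otimes M' \cong \pi^*(\omega_Y \otimes M)(eF), \qquad e:=c-1-\lfloor \mu \rfloor,
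$$
and $R\pi_*\cO_{Y'}(eF)=\cO_Y$ because $0 \le e \le c-1$.
\end{proof}

\section{Cyclic covers along a proper divisor}

In this section the ambient space is not proper, but all sheaves whose cohomology we take have proper support. We use Serre duality in the following form \cite{vdP}.

\begin{theorem}[M. van der Put]
\label{duality}
Let $Y$ be a smooth, separated, partially proper rigid space of pure dimension $n$ with a countable admissible affinoid cover. For coherent sheaves $\cG$ with proper support, there are functorial isomorphisms
$$
\Ext^{n-j}_Y(\cG,\omega_Y) \cong H^j(Y,\cG)^{\vee}.
$$
\end{theorem}

\begin{proposition}
\label{key}
Let $Y$ be as in Theorem \ref{duality}. Let $G$ and $P$ be reduced divisors and let $\Gamma$ be a $\QQ$-divisor with coefficients in $(0,1)$. Assume that no two of them have a common component, that $G+P+\Gamma$ has snc support, and that $G$ is proper over $C$. Let $N \sim_{\QQ} \Gamma$ be a line bundle. Then for all $i$ and all $m \ge 1$, the natural map
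$$
H^i\big(\omega_Y \otimes N(P+G)|_G\big) \to
H^i\big(\omega_Y \otimes N(P+mG+m\lceil \Gamma \rceil)|_{mG}\big)
$$
is injective.
\end{proposition}

\begin{proof}
For a line bundle $L$ we have
$$
R\mathcal{H}om(L|_{mG},\omega_Y) \cong \big(\omega_Y \otimes L^{-1}(mG)\big)|_{mG}[-1].
$$
By Theorem \ref{duality}, it therefore suffices to show that
\begin{equation}
\label{dual}
H^j\big(N^{-1}(-P-m\lceil \Gamma \rceil)|_{mG}\big) \to H^j\big(N^{-1}(-P)|_G\big)
\end{equation}
is surjective for every $j$.

Choose $r \ge 2$ and an isomorphism $N^r \cong \cO_Y(r\Gamma)$. Let $\rho:\widetilde{Y} \to Y$ be the associated normalized cyclic cover (see \cite[\S~3]{EV}). It is defined by the $\ZZ/r\ZZ$-graded locally free algebra
$$
\cA=\bigoplus_{c=0}^{r-1}N^{-c}(\lfloor c\Gamma \rfloor),
$$
whose piece of degree one is $N^{-1}$. Define, scheme-theoretically,
$$
Z':=\rho^{-1}(mG), \qquad \Sigma':=Z' \cap \rho^{-1}(P+m\lceil \Gamma \rceil),
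$$
and let $Z$ and $\Sigma$ be their reductions. The space $Z'$ is proper. Since $G$ has no component in common with $P+\Gamma$, the ideal of $\Sigma'$ in $Z'$ is $\cA(-P-m\lceil \Gamma \rceil)|_{mG}$. Its piece of degree one is the sheaf on the left of \eqref{dual}.

We describe $Z$ and $\Sigma$ near a point of $Y$. Choose coordinates $z_1,\ldots,z_n$ in which all our divisors are coordinate hyperplanes, and let $\gamma \in [0,1)^n$ be the vector of coefficients of $\Gamma$. Units have $r$-th roots near the point. So $\cA$ is locally obtained by analytification from the $C[z_1,\ldots,z_n]$-algebra with basis
$$
z^ue_c \qquad (c \in \ZZ/r\ZZ,\ u \in c\gamma+\ZZ^n,\ u \ge 0),
$$
where $z^ue_c \cdot z^{u'}e_{c'}=z^{u+u'}e_{c+c'}$. The spectrum of this algebra is a finite disjoint union of normal toric varieties. The reduced preimage of $\{z_l=0\}$ is defined by the ideal $J_l$ spanned by the monomials with $u_l>0$. Hence $Z$ and $\Sigma$ are Du Bois by Lemma \ref{toric}. Their ideals in $\cA$ are
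$$
\bigcap_{l \in G}J_l \qquad \mbox{and} \qquad \bigcap_{l \in G}J_l+\bigcap_{l \in P+\Gamma}J_l,
$$
where $l \in G$ means that $\{z_l=0\}$ is a component of $G$. If $\gamma_l=0$, then $J_l=z_l\cA$. If $\gamma_l>0$, then $J_l$ contains the whole piece of degree one. It follows that the piece of degree one of $\cI_{\Sigma \subset Z}$ is $N^{-1}(-P)|_G$.

Thus \eqref{dual} is the degree one part of the surjection in Lemma \ref{lifting}.
\end{proof}

\section{Main theorems}

We begin with the injectivity theorem, from which the other positive results follow.

\begin{theorem}
\label{injectivity}
Let $(Y,\Theta)$ be a pair, let $f:Y \to X$ be proper, and assume that $M \sim_{\QQ} \Theta$ locally over $X$. Let $D$ be an effective divisor with $\Supp D \subset \Supp\{\Theta\}$. Then
$$
R^if_*(\omega_Y \otimes M) \to R^if_*(\omega_Y \otimes M(D))
$$
is injective for every $i$.
\end{theorem}

\begin{proof}
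\textit{Step 1: Reductions.} We may assume that $X$ is affinoid and that $M \sim_{\QQ} \Theta$. By flat base change, we may replace all the data by their products with the closed unit disc. After this, no stratum is contained in a fibre of $f$.

It is enough to prove injectivity on the stalk at a point $x \in X$. Embed $X$ in a closed unit polydisc so that $x$ is the origin. The coordinates $x_1,\ldots,x_e$ then generate the ideal $\fm$ of $x$. Apply Lemma \ref{modification} to $\fm\cO_Y$ and replace $D$ by its pull-back. By the projection formula, this does not change the map under consideration. We are now in the following situation:
\begin{itemize}
\item
$\fm\cO_Y=\cO_Y(-E)$, where $E$ is a divisor which is proper over $C$;
\item
$E+\Theta$ has snc support, and $E$ has no component in common with $P:=\lfloor \Theta \rfloor$;
\item
$\Supp D \subset \Supp\{\Theta\} \cup \Supp E$.
\end{itemize}

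Put $\cF:=\omega_Y \otimes M$. For a coherent sheaf $\cG$ on $Y$, write $\mathsf{H}^i(\cG):=(R^if_*\cG)_x$. If $\cG$ is supported on $E$, this is just $H^i(Y,\cG)$. Let $\xi \in \mathsf{H}^i(\cF)$ map to zero in $\mathsf{H}^i(\cF(D))$. We claim that
\begin{equation}
\label{claim}
\xi \mbox{ lies in the image of } \mathsf{H}^i(\cF(-kE)) \mbox{ for every } k \ge 1.
\end{equation}
Granting this, $\xi$ vanishes in $H^i(Y,\cF/\fm^k\cF)$ for every $k$. Then $\xi=0$ by \eqref{formal} and Krull's intersection theorem.

\medskip

\textit{Step 2: A path of boundaries.} Fix $k$ and an integer $a>k$. The functions $x_1^a,\ldots,x_e^a$ generate $\cO_Y(-aE)$. By Lemma \ref{Bertini}, they have a linear combination whose divisor on $Y$ is $aE+H$, where $H$ is smooth, has no component in common with $E+\Theta$, and $H+E+\Theta$ has snc support. For $0 \le \lambda \le k$, set
$$
\Theta_{\lambda}:=\{\Theta\}+\lambda E+\frac{\lambda}{a}H, \qquad B_{\lambda}:=\lfloor \Theta_{\lambda} \rfloor.
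$$
Since $\lambda/a<1$, the divisor $B_{\lambda}$ is supported on $E$. It increases from $B_0=0$ to $B_k=kE$, and it jumps at finitely many rational values of $\lambda$. Since $aE+H$ is principal, we have
\begin{equation}
\label{linear}
M(-P) \sim_{\QQ} \Theta_{\lambda} \quad \mbox{for every rational } \lambda \in [0,k].
\end{equation}

\medskip

\textit{Step 3: Crossing a jump.} Let $\lambda>0$ be a jump. Let $G$ be the reduced sum of those components of $E$ whose coefficient in $\Theta_{\lambda}$ is an integer. Just before the jump, the round-down is $B_{\lambda}-G$. To prove \eqref{claim}, we assume that $\xi$ lifts to
$$
\xi' \in \mathsf{H}^i(\cF(-B_{\lambda}+G))
$$
and show that it lifts to $\mathsf{H}^i(\cF(-B_{\lambda}))$.

Put $\Gamma:=\{\Theta_{\lambda}\}$ and $N:=M(-P-B_{\lambda})$. Then $N \sim_{\QQ} \Gamma$ by \eqref{linear}, and $\omega_Y \otimes N(P)=\cF(-B_{\lambda})$. No two of $G$, $P$ and $\Gamma$ have a common component. Every component of $E$ belongs to $G$ or to $\Gamma$, and every component of $\{\Theta\}$ outside $E$ belongs to $\Gamma$. So for large $m$ we have
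$$
Q:=-B_{\lambda}+mG+m\lceil \Gamma \rceil \ge D.
$$
Consider the commutative diagram
$$
\begin{CD}
\mathsf{H}^i(\cF(-B_{\lambda}+G)) @>>> \mathsf{H}^i(\cF(Q)) \\
@VVV @VVV \\
H^i(\cF(-B_{\lambda}+G)|_G) @>>> H^i(\cF(Q)|_{mG}).
\end{CD}
$$
The top map factors through $\mathsf{H}^i(\cF) \to \mathsf{H}^i(\cF(D))$, so it kills $\xi'$.

The bottom map is injective by Proposition \ref{key}. To apply that proposition, we use the connected components of the preimage in $Y$ of the \textit{open} unit polydisc. This preimage contains $E$. It is smooth and is proper over an open polydisc, so it satisfies the hypotheses of Theorem \ref{duality}.

Hence $\xi'$ restricts to zero on $G$, and it lifts to $\mathsf{H}^i(\cF(-B_{\lambda}))$. Crossing the jumps one after another proves \eqref{claim}.
\end{proof}

\begin{corollary}
\label{torsionfree}
Let $(Y,\Theta)$, $f$ and $M$ be as in Theorem \ref{injectivity}. Let $Z \subset X$ be a closed analytic subset such that $f^{-1}(Z)$ contains no stratum. Then $R^if_*(\omega_Y \otimes M)$ has no nonzero local section supported in $Z$.

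In particular, if $Y$ is connected, $X$ is reduced and $f$ is surjective, then $R^if_*\omega_Y$ is torsion-free.
\end{corollary}

\begin{proof}
Strata are smooth and connected, so $f^{-1}(Z)$ is nowhere dense in each of them. The hypothesis therefore persists when $X$ is shrunk. We may assume that $X$ is affinoid, that the section is global, and that $M \sim_{\QQ} \Theta$. By prime avoidance, there is a function $t$ on $X$ which vanishes on $Z$ and whose pull-back vanishes identically on no stratum. A section supported in $Z$ is killed by a power of $t$. So it suffices to show that $t$ acts injectively.

Apply Lemma \ref{modification} to $t\cO_Y$. We may then assume that $D:=\operatorname{div}(t)$ has no component in common with $\lfloor \Theta \rfloor$ and that $D+\Theta$ has snc support. For small rational $\delta>0$, we obtain a pair $(Y,\Theta+\delta D)$ whose fractional part contains $\Supp D$, and $M \sim_{\QQ} \Theta+\delta D$. The injection of Theorem \ref{injectivity} for this pair is multiplication by $t$.

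For the last assertion, take $\Theta=0$ and $M=\cO_Y$, and let $Z$ be the support of the torsion subsheaf.
\end{proof}

The passage from these two results to vanishing is Koll\'ar's induction from \cite{Ko1}.

\begin{theorem}
\label{vanishing}
Let $(Y,\Theta)$ be a pair, let $f:Y \to X$ and $g:X \to S$ be proper, and let $L$ be $g$-ample. Assume that $M \sim_{\QQ} \Theta+\epsilon f^*L$ locally over $S$, with $\epsilon>0$ rational. Then $R^jg_*R^if_*(\omega_Y \otimes M)=0$ for all $j>0$ and all $i$.
\end{theorem}

\begin{proof}
We may assume that $S$ is affinoid and that the $\QQ$-linear equivalence is global. We use induction on $\dim Y$, starting with the empty space. Put $\cG^i:=R^if_*(\omega_Y \otimes M)$. Choose an integer $b>\epsilon$ such that $L^b$ is globally generated and $H^j(X,\cG^i \otimes L^b)=0$ for all $j>0$ and all $i$. By Lemma \ref{Bertini}, there is a section $s$ of $L^b$ whose pull-back defines a smooth divisor $H$ transversal to $\Supp \Theta$.

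Locally over $X$ we have $M \sim_{\QQ} \Theta$. So $s:\cG^i \to \cG^i \otimes L^b$ is injective for every $i$, by Corollary \ref{torsionfree}. The adjunction sequence of $H$ therefore gives exact sequences
$$
0 \to \cG^i \to \cG^i \otimes L^b \to R^if_*(\omega_H \otimes M|_H) \to 0.
$$
The induction hypothesis applies to $(H,\Theta|_H)$ and shows that $H^j(X,\cG^i)=0$ for $j \ge 2$. The Leray spectral sequence now yields a commutative diagram with injective top row:
$$
\begin{CD}
H^1(X,\cG^i) @>>> H^{i+1}(Y,\omega_Y \otimes M) \\
@VVV @VVV \\
H^1(X,\cG^i \otimes L^b) @>>> H^{i+1}(Y,\omega_Y \otimes M(H)).
\end{CD}
$$
The right vertical map is injective by Theorem \ref{injectivity}, applied to $g \circ f$ and the pair $(Y,\Theta+\frac{\epsilon}{b}H)$. Since the lower left group is zero, so is $H^1(X,\cG^i)$.
\end{proof}

The next corollary is the rigid analytic form of a theorem of Popa and Schnell \cite{PS}, and we follow their argument.

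\begin{corollary}
\label{generation}
Let $Y$ be a smooth proper rigid space, let $X$ be a projective variety of dimension $n$, and let $f:Y \to X^{\mathrm{an}}$ be a morphism. If $L$ is ample and globally generated on $X$, then $f_*\omega_Y^k \otimes L^{k(n+1)}$ is globally generated for every $k \ge 1$.
\end{corollary}

\begin{proof}
We may assume that $Y$ is connected and that $f_*\omega_Y^k \ne 0$. Blow-ups with smooth centres do not change this sheaf. So we may assume that the image of $f^*f_*\omega_Y^k \to \omega_Y^k$ is $\omega_Y^k(-F)$, where $F$ has snc support. Let $b \ge 0$ be the least integer such that $f_*\omega_Y^k \otimes L^b$ is globally generated. By Lemma \ref{Bertini}, we have $\omega_Y^k \otimes f^*L^b \cong \cO_Y(F+H)$ with $H$ smooth and transversal to $F$.

Put $\theta:=(k-1)/k$ and $M:=\omega_Y^{k-1}(-\lfloor \theta F \rfloor) \otimes f^*L^l$. Then
$$
M \sim_{\QQ} \theta H+\{\theta F\}+(l-\theta b)f^*L.
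$$
As $0 \le \lfloor \theta F \rfloor \le F$, we also have $f_*(\omega_Y \otimes M)=f_*\omega_Y^k \otimes L^l$. By Theorem \ref{vanishing}, this sheaf has no higher cohomology for $l>\theta b$. By GAGA and Castelnuovo--Mumford regularity, it is globally generated for $l>\theta b+n$. Hence $b \le \theta b+n+1$, that is, $b \le k(n+1)$.
\end{proof}

\begin{corollary}
\label{nef}
Let $f:Y \to X$ be a surjective morphism from a connected smooth proper rigid space to a smooth projective curve of genus $g$. Then $f_*\omega_{Y/X}^k$ is a nef vector bundle for every $k \ge 1$. If $g \ge 2$, then for each $k \ge 1$ and all but finitely many fibres $F$,
$$
h^0(Y,\omega_Y^k) \ge (2k-1)(g-1)\,h^0(F,\omega_F^k).
$$
\end{corollary}

\begin{proof}
We use Viehweg's fibre product trick \cite{Vi}. The morphism $f$ is flat, so $\cE:=f_*\omega_{Y/X}^k$ is locally free. By generic smoothness and properness, $f$ is smooth outside finitely many fibres. The $s$-fold fibre product $f^s:Y^s \to X$ is thus a reduced local complete intersection, flat over $X$. Flat base change gives $f^s_*\omega_{Y^s/X}^k \cong \cE^{\otimes s}$.

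Let $\mu:Y' \to Y^s$ be a resolution which is an isomorphism over the smooth locus \cite{Te1}, and let $\nu:Y^{\nu} \to Y^s$ be the normalization. The sheaf $\omega_{Y^{\nu}}$ is $\nu^*\omega_{Y^s}$ multiplied by the conductor ideal. Hence there are inclusions
$$
\mu_*\omega_{Y'}^k \subset \nu_*\omega_{Y^{\nu}}^{[k]} \subset \nu_*\omega_{Y^{\nu}} \otimes \omega_{Y^s}^{k-1} \subset \omega_{Y^s}^k,
$$
which are equalities outside finitely many fibres. Fix $L$ as in Corollary \ref{generation}. That corollary, applied to $Y'$, shows that $\cE^{\otimes s} \otimes \omega_X^k \otimes L^{2k}$ is generically globally generated. This holds for every $s$. So every quotient line bundle of the pull-back of $\cE$ to a finite cover of $X$ has non-negative degree, and $\cE$ is nef.

Finally, the Riemann--Roch theorem gives
$$
h^0(Y,\omega_Y^k) \ge \chi(X,\cE \otimes \omega_X^k)=\deg \cE+(2k-1)(g-1)\operatorname{rank}\cE.
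$$
Here $\deg \cE \ge 0$, and $\operatorname{rank}\cE=h^0(F,\omega_F^k)$ for all but finitely many $F$.
\end{proof}

We turn to the decomposition theorem. The example below is modelled on the Iwasawa manifold.

\begin{theorem}
\label{Heisenberg}
Let $q \in K$ with $0<|q|<1$, let $E_q:=\mathbb{G}_m/q^{\ZZ}$ be the Tate curve, and put $A:=E_q \times E_q$. There is an $E_q$-torsor $f:Y \to A$ such that $\omega_Y \cong \cO_Y$ and $f^*:H^2(A,\cO_A) \to H^2(Y,\cO_Y)$ is zero. Consequently,
$$
Rf_*\omega_Y \not\cong f_*\omega_Y \oplus R^1f_*\omega_Y[-1].
$$
\end{theorem}

\begin{proof}
Consider the following automorphisms of the analytic torus $\mathbb{G}_m^3$:
$$
\alpha(x,y,z)=(qx,y,yz), \quad \beta(x,y,z)=(x,qy,z), \quad \gamma(x,y,z)=(x,y,qz).
$$
The element $\gamma$ commutes with the other two, and $\alpha\beta=\gamma\beta\alpha$. They generate the integral Heisenberg group $\Lambda$, a central extension
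\begin{equation}
\label{extension}
1 \to \langle \gamma \rangle \to \Lambda \to \ZZ^2 \to 1
\end{equation}
whose class generates $H^2(\ZZ^2,\ZZ)$. Put
$$
Y:=\mathbb{G}_m^3/\Lambda=(\mathbb{G}_m^2 \times E_q)/\ZZ^2.
$$
The covering $\mathbb{G}_m^2 \to A$ splits over an admissible cover of $A$, and $\ZZ^2$ acts on the factor $E_q$ by translations. So $Y$ is a rigid space and $f:Y \to A$ is a locally trivial $E_q$-torsor. In particular, $f$ is smooth and proper, and $f_*\cO_Y=\cO_A$. The form $\frac{dx}{x} \wedge \frac{dy}{y} \wedge \frac{dz}{z}$ is $\Lambda$-invariant and trivializes $\omega_Y$.

The group $H^1(E_q,\cO)$ is the cokernel of the operator $x^n \mapsto (q^n-1)x^n$ on $\cO(\mathbb{G}_m)$, and this cokernel is spanned by the constants. Thus $H^1(\ZZ,K) \cong H^1(E_q,\cO)$. By the K\"unneth formula, the top map of the commutative diagram
$$
\begin{CD}
H^2(\ZZ^2,K) @>>> H^2(A,\cO_A) \\
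@VVV @VVf^*V \\
H^2(\Lambda,K) @>>> H^2(Y,\cO_Y)
\end{CD}
$$
is an isomorphism of one-dimensional spaces. The left map is zero, because \eqref{extension} splits after pull-back to $\Lambda$. Hence $f^*=0$. A decomposition of $Rf_*\omega_Y \cong Rf_*\cO_Y$ would give a retraction of $\cO_A \to Rf_*\cO_Y$, and would make $f^*$ injective.
\end{proof}

\section{Comments and open problems}

For projective morphisms of rigid spaces, the decomposition theorem for intersection complexes is treated in a recent paper of Yang \cite{Ya}. Theorem \ref{Heisenberg} shows that properness alone does not give a decomposition even for the canonical sheaf. Of the three assertions in Theorem \ref{Kollar}, this is the only one that needs more than properness over a $p$-adic field.

The residue characteristic of $K$ entered the proof of Main Theorem \ref{main} only through Theorem \ref{Guo}. We have not treated the remaining fields of characteristic zero.

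\begin{problem}
Does Lemma \ref{lifting}, and hence Main Theorem \ref{main}, hold over every complete non-archimedean field of residue characteristic zero?
\end{problem}

Corollary \ref{nef} is a first case of the following question, which has a negative answer for compact complex manifolds.

\begin{problem}
Let $Y \to X$ be a surjective morphism with connected fibres between smooth proper rigid spaces over $C$, and let $F$ be a very general fibre. Is $\kappa(Y) \ge \kappa(F)+\kappa(X)$?
\end{problem}

\end{document}
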